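# Zeros of holonomic sequences: Rubel's conjecture for transcendental first-order functions, and a subpolynomial bound in general

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rubel's conjecture says that the vanishing Taylor coefficients of a solution of a linear differential equation with polynomial coefficients occur along finitely many arithmetic progressions, up to a finite set. We prove it for all transcendental solutions of first-order homogeneous equations, even with algebraic coefficients. For equations of any order, we prove that the zeros outside the progressions number $O_\varepsilon(H^\varepsilon)$ in every interval of length $H$. The previous general bound was $o(H)$.

## 1. Introduction

Let $K$ be a field of characteristic zero. A sequence $u=(u_n)$ in $K$ is *holonomic* if, for all large $n$,
$$\sum_{i=0}^d P_i(n)\,u_{n+i}=0, \tag{1}$$
where the $P_i\in K[x]$ are not all zero. Equivalently, $\sum u_nz^n$ satisfies a linear differential equation with polynomial coefficients. Put $\mathcal Z(u)=\{n:u_n=0\}$.

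When the $P_i$ are constant, the Skolem–Mahler–Lech theorem says that $\mathcal Z(u)$ is *eventually periodic*: it is the union of a finite set and finitely many arithmetic progressions. Rubel [Ru, Problem 16] asked whether this holds for every holonomic sequence. The affirmative answer is known as Rubel's conjecture. It is a special case of the dynamical Mordell–Lang conjecture.

### Previous results

- Bézivin and Laohakosol [BL] proved the conjecture under technical conditions on the differential equation.
- Bell, Burris and Yeats [BBY] proved it when $P_0$ and $P_d$ are nonzero constants. Their method extends to cases where these polynomials have no roots modulo suitable primes; see also [Wi].
- Kadets and Mangoubi [KM] recently proved it for the algebraic first-order functions $(1-2\alpha z+z^2)^{-1/2}$.
- In general, the zeros outside finitely many progressions have density zero, by Bézivin [Be] and Methfessel [Me]. They have Banach density zero, by Bell, Ghioca and Tucker [BGT].

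I know of no general power saving in the literature. Much sparser return sets are known for a different class of dynamical systems [BGKT]. I have not had access to the text of the recent preprint [Ya] on sparse return sets.

### New results

**Theorem A.** Let $F\in K[[z]]$ be transcendental over $K(z)$, with $F'/F$ algebraic over $K(z)$. Let $A\in K[[z]]$ have its coefficients in a finitely generated ring (for example, $A=1$). If $AF=\sum u_nz^n$, then $\mathcal Z(u)$ is eventually periodic.

In particular, Rubel's conjecture holds for every transcendental solution of an equation $a(z)F'=b(z)F$.

Call a set of integers *thin* if, for every $\varepsilon>0$, there is $C_\varepsilon$ such that every interval of length $H\ge1$ contains at most $C_\varepsilon H^\varepsilon$ of its elements.

**Theorem B.** For every holonomic sequence $u$ there is $L\ge 1$ such that, on each residue class modulo $L$, either $u$ is eventually zero or its zeros form a thin set.

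**Corollary C.**

1. If a holonomic sequence vanishes on a set that is not thin, such as the primes or the $k$-th powers, then it vanishes on an infinite arithmetic progression.
2. Let $\Psi(x,v)=(x+1,\mathbf A(x)v)$, with $\mathbf A\in\mathrm{GL}_d(K(x))$. The times at which a well-defined orbit of $\Psi$ meets a given subvariety form a finite union of arithmetic progressions and a thin set.

I do not prove Rubel's conjecture in full. Theorem A does not cover algebraic $F$, and Theorem B gives a thin exceptional set where the conjecture predicts a finite one.

### Method

An [An] showed that the complementary Bell numbers $f(n)$ satisfy $(\sigma^6-1)^rf\equiv0\pmod{2^r}$, where $\sigma$ is the shift, and used this to bound their zeros. Such a congruence makes a sequence an analytic function of its index on small non-archimedean discs, as in Skolem's method; see also [Ca].

For Theorem A we find a prime and a normalization for which a congruence of An's type holds. In general no prime gives a direct interpolation, as the example $\binom{2n}{n}$ shows [BBY]. For Theorem B we work, for $n\approx H$, with the amplitudes in the asymptotic expansion of $u_n$. These divergent series become analytic functions over Robinson's asymptotic field [LR].

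We then count zeros by the determinant method of Bombieri–Pila and Pila–Wilkie [BP, PW], in a rigid analytic form (compare [BK]). As I recall, asymptotics and lattice-point counting were combined for the Legendre recurrence in [MW].

## 2. Proof of Theorem A

Let $v$ be the $p$-adic valuation, with $v(p)=1$.

**Lemma 2.1.** Over a finite extension of $\mathbb Q_p$, suppose that
$$\sum u_nz^n=e^{cz^k}\sum g_nz^n,$$
where $k\geq1$, $v(c)=0$, and $v(g_n)\ge -nw$ for some $w<1/(k(p-1))$. Then $\mathcal Z(u)$ is eventually periodic.

*Proof.* Fix $0\le r<k$ and put $f(m)=m!\,c^{-m}u_{km+r}$. Then
$$f(m)=\sum_{i\ge0}\binom mi\,i!\,c^{-i}g_{ki+r}.$$
Since $v(i!)=i/(p-1)-O(\log i)$, there is $\delta>0$ with
$$v\big((\sigma-1)^if(0)\big)=v(i!\,g_{ki+r})\ge\delta i-O(1).$$
This is the congruence of An's type.

By Amice [Am], $\lfloor i/p^h\rfloor!\binom{a+p^hX}{i}\in\mathbb Z_p[X]$ for all $a\in\mathbb Z$. Choose $h$ with $p^{-h}<\delta$. Then each $f(a+p^hX)$ is a power series whose coefficients tend to zero. By Strassmann's theorem it vanishes identically or has finitely many zeros in $\mathbb Z_p$. ∎

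Dividing by a monomial, assume $F(0)=1$. Write
$$s(z)=zF'/F=\sum_{n\ge1}s_nz^n,\qquad F=\exp\sum_{n\geq1} s_nz^n/n .$$
By Eisenstein's theorem, the $s_n$ lie in a finitely generated ring $R\subset K$. Enlarge $R$ to contain the coefficients of $A$ and of a nonzero polynomial $P$ with $P(z,s(z))=0$. After localizing, some coefficient of $P$ is a unit, and $R$ is étale over a polynomial ring $\mathbb Z[t_1,\dots,t_e]$.

We use the rank-one case of Grothendieck's $p$-curvature conjecture. It is due to Chudnovsky and Chudnovsky [CC] over number fields; see André [And] for arbitrary ground fields of characteristic zero.

> If $a\in R[[z]]$ is algebraic and $a^{(p-1)}+a^p\in pR[[z]]$ for all but finitely many primes $p$, then $\exp\int a$ is algebraic.

**Choice of a prime.** For $a=s/z$ we have
$$a^{(p-1)}+a^p\equiv\sum_{j\geq1}(s_j^p-s_{pj})z^{p(j-1)}\pmod p .$$
The series $F$ is transcendental, and the rings $R/pR$ are reduced and Jacobson. So for infinitely many $p$ there are a maximal ideal $\mathfrak m\ni p$ and an index $j$ with $s_{pj}\not\equiv s_j^p\pmod{\mathfrak m}$. For such an $\mathfrak m$, let $k$ be the least such $j$.

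We claim that $k$ is bounded independently of $\mathfrak m$. Let $\mathbb F=R/\mathfrak m$, a finite field. Consider the differential $\omega=\bar s\,dz/z$ on the smooth projective curve with function field $\mathbb F(z,\bar s)$. The genus of this curve and the degree of the polar divisor of $\omega$ are bounded in terms of $\deg P$.

The Cartier operator $\mathcal C$ does not increase pole orders. Hence the nonzero differential
$$\mathcal C\omega-\omega=\sum_j(\bar s_{pj}^{\,1/p}-\bar s_j)\,z^{j-1}dz$$
has a bounded number of zeros, counted with multiplicity. It has a zero of order $k-1$, which proves the claim.

We may therefore fix $\mathfrak m$ with $p\ge2k$. Let $\mathcal O$ be the ring of integers of the unramified extension of $\mathbb Q_p$ with residue field $\mathbb F$, and let $\varphi$ be its Frobenius automorphism. Lift the residues of the $t_i$ to algebraically independent elements of $\mathcal O$. Hensel's lemma extends this choice to a map $R\to\mathcal O$ lifting $R\to\mathbb F$. The map is injective because $R$ is a domain algebraic over $\mathbb Z[t_1,\dots,t_e]$. Regard $R$ as a subring of $\mathcal O$.

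**Removing an exponential.** The element $c=(s_k-\varphi^{-1}(s_{pk}))/k$ is a unit of $\mathcal O$. We have
$$e^{-cz^k}F=\exp\sum s_n^*z^n/n,$$
where $s_k^*=s_k-kc$ and $s_n^*=s_n$ for $n\ne k$. By construction,
$$s^*_{pj}\equiv\varphi(s_j^*)\pmod p\qquad(1\le j\le k). \tag{2}$$

Define $\tilde s_{p^lj}=\varphi^l(s_j^*)$ for $p\nmid j$ and $l\ge0$. Since $\tilde s_{pn}=\varphi(\tilde s_n)$, the Dieudonné–Dwork lemma gives $G:=\exp\sum\tilde s_nz^n/n\in\mathcal O[[z]]$. Thus
$$e^{-cz^k}AF=AG\exp\sum_{p\mid n}b_nz^n,\qquad b_n=\frac{s_n^*-\tilde s_n}{n}. \tag{3}$$

For every $n$ divisible by $p$ we have $(p-1)v(b_n)+n/k>1$. There are three cases.

- If $n=pj$ with $j\le k$, then $v(b_n)\ge0$ by (2), and $n/k\ge2$.
- If $n=pj$ with $j>k$ and $p\nmid j$, then $v(b_n)\ge-1$ and $n/k>p$.
- If $v(n)=l\ge2$, then $v(b_n)\ge-l$ and $n/k\ge2p^{l-1}\ge lp$.

Also $v(b_n)\ge-\log n/\log p$. So there is $w$ with $0<w<1/(k(p-1))$ such that $v(b_n)+nw>1/(p-1)$ for all these $n$. Expand the exponential in (3) and use $v(l!)\le l/(p-1)$. The $n$-th coefficient of (3) then has valuation at least $-nw$. Lemma 2.1 completes the proof. ∎

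The rest of the paper proves Theorem B. We write $e(t)=e^{2\pi\mathrm it}$, and $O(n^{-\infty})$ for a quantity that is $O(n^{-C})$ for every $C$.

## 3. Formal expansions

Let $\mathcal P=\bigcup_q\mathbb C((x^{-1/q}))$. Let $\mathcal Q$ be the $\mathbb C$-span of the $x^a$ with $a\in\mathbb Q$ and $0<a<1$. Fix a $\mathbb Q$-subspace $V$ with $\mathbb C=\mathbb Q\oplus V$, and put
$$\mathcal F=\bigoplus_{\gamma\in V}\mathcal P[\log x]\,x^\gamma,\qquad \mathcal E=\bigoplus_{Q\in\mathcal Q}\mathcal F\,e^Q .$$
These are group rings of torsion-free abelian groups over $\mathcal P[\log x]$, so they are domains. They carry the derivation $\partial=d/dx$ and the automorphism $\sigma:x\mapsto x+1$, which commute. Let $\mathcal E_0\subset\mathcal E$ be the subring in which every $Q$ has purely imaginary coefficients.

For $a\ne0$, let $\deg a$ be the largest exponent of $x$ in the $\mathcal P$-coefficients of $a$. Then
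$$\deg(ab)=\deg a+\deg b,\qquad \deg a'\le\deg a-\delta, \tag{4}$$
where $\delta>0$ depends only on the $Q$ occurring in $a$. The same holds after extending the constants.

A sequence *has expansion* $F\in\mathcal F$ if, for every $C$, it differs by $O(n^{-C})$ from each sufficiently long truncation of $F$. By Borel's lemma, every $F$ is the expansion of a smooth function whose derivatives have expansions $F',F'',\dots$.

**Lemma 3.1.** The rings $\mathcal E$ and $\mathcal E_0$ have no nonzero proper differential ideals. Let $\mathcal M$ be a differential field with field of constants $C\supseteq\mathbb C$. Then every differential $\mathbb C$-algebra homomorphism $\mathcal E\to\mathcal M$ induces an injection $C\otimes_{\mathbb C}\mathcal E\to\mathcal M$.

*Proof.* First, the constants of $\mathcal E$ are $\mathbb C$. Since $\partial$ preserves the summands, suppose $(fx^\gamma e^Q)'=0$, where $f=c\log^sx+b\log^{s-1}x+\cdots$ and $c\neq0$. Then $c'/c=-\gamma/x-Q'$. But $c'/c=(\deg c)/x+{}$lower terms. So $Q=0$, $\gamma=0$ and $c\in\mathbb C$. If $s\geq1$, then $b'=-sc/x$, which is impossible in $\mathcal P$.

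In a nonzero differential ideal, choose $a\neq0$ involving the fewest monomials $x^\gamma e^Q$. After multiplying by a unit, the monomial $1$ occurs. Among elements of the ideal with this support, choose $a$ whose coefficient of $1$ has least degree in $\log x$, and make that coefficient monic. Minimality forces $a'=0$, so $a$ is a unit.

Finally, suppose $\sum c_ia_i=0$ in $\mathcal M$ is a shortest nontrivial relation with $a_i\in\mathcal E$ and with $c_i\in C$ linearly independent over $\mathbb C$. For these $c_i$, the possible $a_1$ form a nonzero differential ideal, so we may take $a_1=1$. Differentiating gives a shorter relation. Hence all $a_i$ lie in $\mathbb C$, a contradiction. ∎

Call $g\in\mathcal E$ *shift-finite* if its shifts $\sigma^tg$, $t\ge0$, span a finite-dimensional space over the field of algebraic functions in $\mathcal P$. The shift-finite elements form a vector space closed under $\partial$.

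The next lemma excludes behaviour like that of $\sin(\pi\sqrt n)$, which vanishes on the squares. Its proof uses classical arguments of Ostrowski–Kolchin and Hölder type.

**Lemma 3.2.** Let $\mathcal E\to\mathcal M$ and $C$ be as in Lemma 3.1. Let $g_1,\dots,g_m$ be shift-finite, with $m\geq1$. Let $\kappa_j\in\mathcal M$ be algebraic over $C(x)$, and let $E_j\in\mathcal M^\times$ satisfy $E_j'=\kappa_j'E_j$. Suppose $\sum E_jg_j=0$. Then there is a set $J$ of indices such that $(g_j)_{j\in J}$ is linearly dependent over $\mathbb C$ and $\kappa_i'=\kappa_j'$ for all $i,j\in J$.

*Proof.* We may assume that $\mathcal M$, and hence $C$, is algebraically closed. By Lemma 3.1, $\mathcal L=\operatorname{Frac}(C\otimes\mathcal E)$ is a subfield of $\mathcal M$. Extend $\sigma$ to $\mathcal L$, fixing $C$, and then to the algebraic closure $\overline{\mathcal L}$. It still commutes with $\partial$, because derivations extend uniquely to algebraic extensions. Put $\mathcal A=\overline{C(x)}$ and
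$$\mathcal L_0=\mathcal A\big(\sigma^t\partial^sg_j:\ t\ge0,\ 0\le s\le m,\ 1\le j\le m\big).$$
This field is finitely generated over $\mathcal A$, and $\sigma\mathcal L_0\subset\mathcal L_0$.

Choose a minimal set $J$ carrying a nontrivial relation $\sum_{j\in J}c_jE_jg_j=0$ with $c_j\in C$. If $|J|=1$ we are done. Otherwise the matrix
$$\big((\partial+\kappa_j')^sg_j\big)_{0\le s\le|J|-2,\ j\in J}$$
has entries in $\mathcal L_0$. It has rank $|J|-1$ by the Wronskian criterion, and its kernel is spanned by $(c_jE_j)$. So for $i,j\in J$ we have $E:=E_i/E_j\in\mathcal L_0$. Put $\kappa=\kappa_i-\kappa_j$. We show in three steps that $\kappa'=0$.

*Step 1: a nontrivial integer combination of shifts of $\kappa$ is constant.* The elements $\sigma^tE$ are algebraically dependent over $\mathcal A$. Take a relation with the fewest monomials, divide it by one of its terms, and differentiate. By minimality all the resulting coefficients vanish. This gives $a\in\mathcal A^\times$ and integers $\beta_t$, not all zero, such that $\eta=\sum\beta_t\sigma^t\kappa$ satisfies $d\eta=-da/a$.

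On a smooth projective curve, $da/a$ has only simple poles, whereas a pole of $\eta$ gives a multiple pole of $d\eta$. So $\eta$ has no poles and is constant.

*Step 2: $\kappa$ is a polynomial.* Let $\Sigma\subset C$ be the finite set of points over which some branch of $\kappa$ has a pole or ramifies. The corresponding set for $\sigma^t\kappa$ is $\Sigma-t$. Suppose $\Sigma\neq\emptyset$. Choose $\alpha\in\Sigma$ with $\alpha-s\notin\Sigma$ for all integers $s\ge1$, and let $t$ be largest with $\beta_t\ne0$.

Then $\sigma^t\kappa$ is singular over $\alpha-t$, while every branch of every other term of $\eta$ is regular there. This contradicts Step 1. So $\Sigma=\emptyset$, and the Riemann–Hurwitz formula gives $\kappa\in C[x]$.

*Step 3: $\kappa$ is constant.* Write the norm of $E$ from $\mathcal L(E)$ to $\mathcal L$ as $a/b$, with $a,b\in C\otimes\mathcal E$. Then $a'b-ab'=l\kappa'ab$, where $l=[\mathcal L(E):\mathcal L]$. By (4), the left side has degree less than $\deg(ab)$. Since $\kappa'$ is a polynomial, it is zero.

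Thus the ratios $E_i/E_j$, for $i,j\in J$, are constant. So $(g_j)_{j\in J}$ is dependent over $C$, and hence over $\mathbb C$ by Lemma 3.1. ∎

## 4. Counting over the asymptotic field

Fix real numbers $H_\nu\geq2$ tending to infinity, and a nonprincipal ultrafilter on the indices $\nu$. In this section, limits over $\nu$ and "almost all $\nu$" refer to this ultrafilter. For a complex sequence $a=(a_\nu)$ put
$$\|a\|=\exp\lim_\nu\frac{\log|a_\nu|}{\log H_\nu},\qquad \mathbb K=\{\|a\|<\infty\}\big/\{\|a\|=0\}.$$
Then $\mathbb K$ is a non-archimedean valued field containing $\mathbb C$, and $\|\cdot\|$ is trivial on $\mathbb C$. It is algebraically closed, since a monic equation can be solved for each $\nu$. An integer sequence of norm less than $1$ is zero for almost all $\nu$.

Suppose $a_k\to0$ in $\mathbb K$. Choose real numbers $b_k\to\infty$ and representatives with $|a_{k,\nu}|\le H_\nu^{-b_k}$ for all $\nu$. Then $\sum a_k$ converges to the class of $\sum_{k\le\log H_\nu}a_{k,\nu}$. So $\mathbb K$ is complete.

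Let $T$ be the Tate algebra over $\mathbb K$ in $s$ variables. It consists of the power series whose coefficients tend to zero, with the maximum norm on coefficients. The same truncation associates to each $f\in T$ complex polynomials $f_\nu$ such that $(f_\nu(\xi_\nu))$ represents $f(\xi)$ whenever $\xi_\nu\in[-1,1]^s$.

We use the following standard facts [BGR, Chapters 5–7]. The ring $T$ is Noetherian. Let $\mathfrak p\subset T$ be prime, and put $\mathcal B=T/\mathfrak p$ and $r=\dim\mathcal B$.

- **(T1)** There are $Y_1,\dots,Y_r\in T$, of norm at most $1$, such that $\mathcal B$ is a finite module over $\mathbb K\langle Y_1,\dots,Y_r\rangle$.
- **(T2)** Let $\Omega$ be the vector space over $\operatorname{Frac}\mathcal B$ generated by the $dX_i$, with relations $df=0$ for $f\in\mathfrak p$. Then $\dim\Omega\ge r$.

Fact (T1) is Noether normalization. Fact (T2) follows from the Nullstellensatz, because every tangent space of $\mathcal B$ has dimension at least $r$.

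A family $S=(S_\nu)$ of finite sets of integers is *large* if $\lim\log|S_\nu|/\log H_\nu>0$. A *point* of $S$ is a sequence $n=(n_\nu)$ with $n_\nu\in S_\nu$ for almost all $\nu$.

Given maps $\xi_\nu:S_\nu\to[-1,1]^s$, each point $n$ determines $\xi(n)\in\mathbb K^s$. For a subfamily $S'$, let $I(S')\subset T$ be the ideal of series vanishing at $\xi(n)$ for all points $n$ of $S'$. Call $Z\in T$ *integer-valued* if there are maps $z_\nu:S_\nu\to\mathbb Z$ such that $(z_\nu(n_\nu))$ represents $Z(\xi(n))$ for every point $n$.

**Lemma 4.1.** If $S$ is large, it has a large subfamily $S'$ such that $\mathfrak p=I(S')$ is prime and, with $r=\dim T/\mathfrak p$, any $r+1$ integer-valued series are algebraically dependent over $\mathbb K$ modulo $\mathfrak p$.

*Proof.* By Noetherianity, choose a large $S'$ for which $\mathfrak p=I(S')$ is maximal among the ideals of large subfamilies. Then $I(S'')=\mathfrak p$ for every large $S''\subset S'$.

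Suppose $fg\in\mathfrak p$. Split $S'_\nu$ according to whether $|f_\nu|\le|g_\nu|$ at $\xi_\nu(n)$. One of the two parts is large, and the smaller of $f,g$ vanishes at all its points. So $\mathfrak p$ is prime.

If $r=0$, then $T/\mathfrak p=\mathbb K$ and there is nothing more to prove. Assume $r\ge1$, and let $Z_0,\dots,Z_r$ be integer-valued.

Divide $[-1,1]^s$ into cubes of side at most $H_\nu^{-\eta}$. For small $\eta>0$, the fullest cube gives a large $S''\subset S'$. Take $Y_1,\dots,Y_r$ as in (T1), and subtract constants so that they vanish at one point of $S''$. Then $\|Y_i(\xi(n))\|\le e^{-\eta}$ at every point of $S''$.

Let $\beta_1,\dots,\beta_b\in T$ give module generators in (T1), with norms at most $1$. Express multiplication by each $Z_i$ on these generators and iterate. This gives a constant $C_1\geq1$ such that, for all multi-indices $\alpha$,
$$Z^\alpha\equiv\sum_{\tau,i}a_{\alpha\tau i}\,Y^\tau\beta_i\pmod{\mathfrak p},\qquad\|a_{\alpha\tau i}\|\le C_1^{1+|\alpha|}. \tag{5}$$

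Let $\alpha$ range over $\{0,\dots,D-1\}^{r+1}$, and put $\mu=D^{r+1}$. For any points $n^1,\dots,n^\mu$ of $S''$, consider $\Delta=\det\big(Z^\alpha(\xi(n^l))\big)$. Expand it by multilinearity using (5). Each nonzero term uses $\mu$ distinct pairs $(\tau,i)$. At most $bt^r$ pairs have $|\tau|<t$, for an integer $t\geq1$. So for large $D$ the degrees $|\tau|$ in such a term sum to at least $c\mu^{1+1/r}$, with $c>0$ fixed. Hence
$$\log\|\Delta\|\le\mu\big(O(D)-c\eta D^{1+1/r}\big).$$
Fix $D$ so that the right side is negative.

Since $\Delta$ is represented by integer determinants, these vanish for almost all $\nu$. The points were arbitrary. So for almost all $\nu$, the integer matrix $(z_\nu(n)^\alpha)$, with columns indexed by all $n\in S''_\nu$, has rank less than $\mu$.

Choose a linear relation among its rows whose largest coefficient has modulus $1$. These relations define a nonzero polynomial $P$ over $\mathbb K$ with $P(Z_0,\dots,Z_r)\in I(S'')=\mathfrak p$. ∎

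If $n_\nu\in[H_\nu,2H_\nu]$, then $\|n^\gamma\log^sn\|=e^{\operatorname{Re}\gamma}$. So every $F\in\mathcal F$ converges at $n$, giving $F(n)\in\mathbb K$. This value is represented by the values at $n_\nu$ of any sequence with expansion $F$.

**Proposition 4.2.** For $1\le j\le m$, let $\theta_j\in\mathbb R$ and $F_j\in\mathcal F$, and let $\psi_j\in\mathcal Q$ have real coefficients. Let $Q_0\in\mathcal Q$, and put $g_j=e^{Q_0+2\pi\mathrm i\psi_j}F_j$. Assume:

- **(a)** each $g_j$ is shift-finite;
- **(b)** for each $\theta$, the $g_j$ with $\theta_j=\theta$ are linearly independent over $\mathbb C$;
- **(c)** there is $C_0$ such that $\operatorname{dist}(b(\theta_i-\theta_j),\mathbb Z)\ge(2b)^{-C_0}$ for all integers $b\ge1$ whenever $\theta_i\ne\theta_j$.

Let $c_j\in\mathbb K$ be not all zero, and let $S_\nu\subset[H_\nu,2H_\nu]$. If
$$\sum_jc_j\,e\big(\theta_jn+\psi_j(n)\big)F_j(n)=0\quad\text{in }\mathbb K$$
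at every point $n$ of $S$, then $S$ is not large.

*Proof.* Suppose $S$ is large, and discard the terms with $c_j=0$.

*Analytic interpolation.* Put $\phi_j=\theta_jx+\psi_j$, and let $y_j(n)$ be the fractional part of $\phi_j(n)$. Let $\varpi_\nu=H_\nu^{-\eta}$, with $\eta>0$ small. By pigeonhole, after passing to a large subfamily, each of $n/H_\nu,y_1(n),\dots,y_m(n)$ varies by at most $\varpi_\nu$ on $S_\nu$. Fix a point $n^0$ and set
$$\xi_0(n)=\frac{n-n^0}{\varpi n^0},\qquad\xi_j(n)=\frac{y_j(n)-y_j(n^0)}{\varpi}.$$

Work in $T=\mathbb K\langle X_0,\dots,X_m\rangle$. Since $\|\varpi\|<1$, the substitutions
$$x^\gamma\mapsto(n^0)^\gamma(1+\varpi X_0)^\gamma,\qquad\log x\mapsto\log n^0+\log(1+\varpi X_0)$$
extend termwise to a ring homomorphism $\iota:\mathcal F\to T$. It satisfies $d\,\iota(F)=\iota(F')\,d\,\iota(x)$. By Taylor's theorem, $\iota(F)(\xi(n))=F(n)$. Put
$$Z_0=\iota(x),\qquad Z_j=\iota(\phi_j)-y_j(n^0)-\varpi X_j,\qquad U_j=c_j\,e(y_j(n^0))\exp(2\pi\mathrm i\varpi X_j).$$
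At $\xi(n)$ these take the values $n$, $\lfloor\phi_j(n)\rfloor$ and $c_je(\phi_j(n))$. So the $Z_j$ are integer-valued, the $U_j$ are units, and $\sum U_j\iota(F_j)\in I(S)$.

Take $S'$, $\mathfrak p$ and $r$ from Lemma 4.1, and let $\mathcal M_0=\operatorname{Frac}(T/\mathfrak p)$.

*Choice of a derivation.* The series $Z_0$ takes more than one value on $S'$, so it is transcendental over $\mathbb K$ in $\mathcal M_0$. Extend it to a transcendence basis $t_1=Z_0,t_2,\dots,t_{r'}$ of $\mathbb K(Z_0,\dots,Z_m)$. Lemma 4.1 gives $r'\le r$.

The formulas for the $Z_j$ show that the $dZ_j$ span $\Omega$. Hence the $dt_l$ span $\Omega$, and by (T2) they form a basis. So for any rationals $q_2,\dots,q_r$ there is a $\mathbb K$-derivation $\partial$ of $\mathcal M_0$ that obeys the chain rule for series in $T$ and satisfies $\partial Z_0=1$ and $\partial t_l=q_l$.

Put $\kappa_j=2\pi\mathrm i(\theta_jZ_0-Z_j)$. A difference $\kappa_i-\kappa_j$ that is not in $\mathbb K$ has a nonzero partial derivative with respect to some $t_l$. Choosing the $q_l$ outside finitely many proper affine subspaces, we ensure that
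$$\partial(\kappa_i-\kappa_j)=0\ \Longrightarrow\ \kappa_i-\kappa_j\in\mathbb K. \tag{6}$$
The elements $t_l-q_lZ_0$ are constants for $\partial$. So each $\kappa_j$ is algebraic over the field generated by $Z_0$ and the constants.

*Conclusion.* Let $\mathcal M$ be the fraction field of the group ring $\bigoplus_{Q\in\mathcal Q}\mathcal M_0e^Q$, with $\partial e^Q=\iota(Q')e^Q$. Then $\iota$ extends to a differential homomorphism $\mathcal E\to\mathcal M$. The elements $E_j=U_je^{-2\pi\mathrm i\psi_j}$ satisfy
$$\partial E_j=(\partial\kappa_j)E_j,\qquad\sum_j E_j\,\iota(g_j)=0.$$

By Lemma 3.2, (b) and (6), there are $i,j$ with $\theta_i\ne\theta_j$ and $\kappa_i-\kappa_j\in\mathbb K$. Evaluate this difference at two points $n,n'$ of $S'$ with $n_\nu<n'_\nu$, and subtract. The sequence
$$\operatorname{dist}\big((n'_\nu-n_\nu)(\theta_i-\theta_j),\mathbb Z\big)$$
then has norm zero. Since $1\le n'_\nu-n_\nu\le H_\nu$, this contradicts (c). ∎

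## 5. Asymptotics of a holonomic sequence

We prove Theorem B by induction on the order $d$ in (1). The case $d=0$ is trivial. We may assume that $P_0P_d\ne0$ and that $u$ is not eventually zero.

### 5.1. A complex embedding

Let $\Lambda\subset\overline K$ be the finite set of nonzero roots of the polynomials $\sum_{i\in I}\operatorname{lc}(P_i)X^i$. Here $\operatorname{lc}$ is the leading coefficient, and $I$ ranges over the nonempty subsets of $\{i:P_i\neq0\}$. The $u_n$, the coefficients of the $P_i$, and $\Lambda$ lie in one finitely generated field.

Embed this field in $\mathbb C$ so that no transcendental ratio $\zeta$ of elements of $\Lambda$ has modulus $1$. To do so, take a transcendence basis $t=(t_1,\dots,t_e)$. On a suitable small ball in $\mathbb C^e$, the roots of the minimal polynomial of each such $\zeta$ over $\mathbb Q(t)$ are nonconstant holomorphic functions. Almost every point of the ball has algebraically independent coordinates and gives no root of modulus $1$. Send $t$ to such a point and extend.

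Thus every ratio $\zeta$ of modulus $1$ is algebraic. If it is not a root of unity, Baker's theorem [Ba, Theorem 3.1] gives a constant $C$ with
$$|\zeta^b-1|\ge(2b)^{-C}\qquad(b\ge1). \tag{7}$$
Choose $L$ so that $\zeta^L=1$ for each ratio $\zeta$ that is a root of unity.

Write (1) as $\mathbf u(n+1)=\mathbf A(n)\mathbf u(n)$, where $\mathbf u(n)=(u_n,\dots,u_{n+d-1})^{\mathsf T}$ and $\mathbf A\in\mathrm{GL}_d(\mathbb C(x))$ is the companion matrix. For $0\le s<d$, let row $s$ of $\mathbf B(x)$ be the first row of $\mathbf A(x+sL-1)\cdots\mathbf A(x)$. Then $\mathbf B(n)\mathbf u(n)=(u_{n+sL})_{0\le s<d}$.

If $\det\mathbf B=0$, each subsequence $(u_{Ln+a})_n$ satisfies a recurrence of order less than $d$, and Theorem B follows by induction. **From now on assume $\det\mathbf B\ne0$.**

### 5.2. Formal and actual solutions

The formal classification of linear difference systems ([Tu]; [PS, Chapter 6]) gives a matrix $\Phi\in\mathrm{GL}_d(\mathcal P[\log x])$ and functions
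$$w_j(x)=\Gamma(x)^{\mu_j}\lambda_j^xe^{Q_j(x)}x^{\gamma_j}\qquad(\mu_j\in\mathbb Q,\ \lambda_j\in\mathbb C^\times,\ Q_j\in\mathcal Q,\ \gamma_j\in\mathbb C)$$
such that, with the ratios expanded in $\mathcal P$,
$$\mathbf A\Phi=(\sigma\Phi)\operatorname{diag}\big(w_j(x+1)/w_j(x)\big). \tag{8}$$

Let $(f_1,\dots,f_d)$ be the first row of $\Phi$. Since $\mathbf A$ is a companion matrix, each $f_j$ is nonzero, and $g=e^{Q_j}x^{\gamma_j}f_j$ satisfies
$$\sum_iP_i(x)\,\lambda_j^i\,\big(x(x+1)\cdots(x+i-1)\big)^{\mu_j}\,\sigma^ig=0. \tag{9}$$
So $g$ is shift-finite. The terms of highest degree in (9) show that $\lambda_j\in\Lambda$.

The next lemma is classical (Birkhoff–Trjitzinsky). We include a proof by Levinson's method.

**Lemma 5.1.** For large $n$ we have $u_n=\sum_ja_jw_j(n)\tilde f_j(n)$, where the $a_j\in\mathbb C$ are not all zero and $\tilde f_j$ has expansion $f_j$.

*Proof.* Choose matrices $\tilde\Phi(n)$ with expansion $\Phi$. For large $n$ they are invertible, with polynomially bounded inverses. Fix $j$, put $r_i=w_i/w_j$, and seek a solution of the system in the form $w_j(n)\tilde\Phi(n)\mathbf v(n)$. By (8), the system becomes
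$$v_i(n+1)=\frac{r_i(n+1)}{r_i(n)}v_i(n)+(R(n)\mathbf v(n))_i,\qquad R(n)=O(n^{-\infty}).$$

For large $x$, the derivative of $\log|r_i(x)|$ is either at most $-cx^{\delta-1}$ for some $c,\delta>0$, or at least $-C/x$ for some $C\ge0$. In these two cases respectively, impose
$$v_i(n)=\sum_{n_0\le l<n}\frac{r_i(n)}{r_i(l+1)}(R(l)\mathbf v(l))_i,\qquad v_i(n)=\delta_{ij}-\sum_{l\ge n}\frac{r_i(n)}{r_i(l+1)}(R(l)\mathbf v(l))_i .$$
In the first sum the ratios have modulus at most $1$, and they are $O(n^{-\infty})$ for $l<n/2$. In the second sum they have modulus at most $((l+1)/n)^C$.

For large $n_0$, these equations therefore define a contraction on bounded sequences. Its fixed point solves the system and satisfies $v_i(n)=\delta_{ij}+O(n^{-\infty})$. The $d$ solutions so obtained are independent, so $\mathbf u$ is a linear combination of them. ∎

### 5.3. The dominant terms

Put $W_j(n)=\Gamma(n)^{\mu_j}|\lambda_j|^ne^{\operatorname{Re}Q_j(n)}$. Any two of these functions are either identical, or the ratio of the smaller to the larger is $O(n^{-\infty})$. Let $W$ be the largest one with $a_j\ne0$. Keep only the indices with $a_j\neq0$ and $W_j=W$. They share $\mu_j$, $|\lambda_j|$ and $Q_0:=\operatorname{Re}Q_j$.

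Fix a residue class $n\equiv a\pmod L$. Write $\lambda_j=|\lambda_j|e(\theta_j)\zeta_j$, where $\zeta_j^L=1$ and $\theta_j\in\mathbb R$ depends only on $\lambda_j^L$. Write $Q_j=Q_0+2\pi\mathrm i\psi_j$. Group the indices into blocks $J$ according to the pair $(\theta_j,\psi_j)$. On the residue class we get
$$\frac{u_n}{W(n)}=\sum_Je\big(\theta_Jn+\psi_J(n)\big)\tilde F_J(n)+O(n^{-\infty}), \tag{10}$$
where $\tilde F_J$ has expansion $F_J=\sum_{j\in J}a_j\zeta_j^ax^{\gamma_j}f_j$.

Each $F_J$ is nonzero. Indeed, by (8), the $(s,j)$ entry of $\mathbf B\Phi$ is $(\sigma^{sL}f_j)\,w_j(x+sL)/w_j(x)$. For $j\in J$ this equals $h_sx^{-\gamma_j}\sigma^{sL}(x^{\gamma_j}f_j)$, with $h_s\in\mathcal P$ independent of $j$. Consider the nonzero vector with entries $a_j\zeta_j^ax^{\gamma_j}$ for $j\in J$ and $0$ elsewhere. The invertible matrix $\mathbf B\Phi$ sends it to $(h_s\sigma^{sL}F_J)_s$. So $F_J\neq0$.

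The data in (10) satisfy the hypotheses of Proposition 4.2. Condition (a) follows from (9), and (c) follows from (7). Condition (b) holds because the $F_J$ are nonzero and blocks with the same $\theta$ have different $\psi$.

## 6. Proofs of Theorem B and Corollary C

Suppose the zeros of $u$ in the class $a\bmod L$ are not thin. Then there are $\varepsilon>0$ and positive integers $M_\nu$ and $H_\nu\to\infty$ such that $[M_\nu,M_\nu+H_\nu]$ contains at least $H_\nu^\varepsilon$ of these zeros. After passing to a subsequence, one of two cases holds.

**Case 1: $\log M_\nu/\log H_\nu$ is bounded.** Cover the interval by $O(\log H_\nu)$ dyadic intervals. One of them, $[N_\nu,2N_\nu]$, contains $\gg H_\nu^\varepsilon/\log H_\nu$ of the zeros. Then $N_\nu\to\infty$ and $N_\nu\le H_\nu^{O(1)}$. So these zeros form a large family at the scale $(N_\nu)$. By (10), this contradicts Proposition 4.2 with all $c_J=1$.

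**Case 2: $\log M_\nu/\log H_\nu\to\infty$.** For each frequency $\theta$ in (10), put
$$G_\theta=\sum_{\theta_J=\theta}e^{2\pi\mathrm i\psi_J}F_J\in\mathcal E_0\setminus\{0\}.$$
Realize the $F_J$ by smooth functions using Borel's lemma, and call the resulting functions $\tilde G_\theta$.

By Lemma 3.1, there is an identity $1=\sum_{s\le s_0}b_s\,\partial^sG_\theta$ with $b_s\in\mathcal E_0$. Realizations of elements of $\mathcal E_0$ grow at most polynomially. Together with (4), this gives $C,\delta>0$ such that, for large $x$,
$$\max_{s\le s_0}|\tilde G_\theta^{(s)}(x)|\ge x^{-C},\qquad\tilde G_\theta^{(s)}(x)=O_s(x^{C-s\delta})\quad\text{for all }s.$$

Choose $s_1\ge s_0$ with $(s_1+1)\delta\ge2C+2$. Write $n=M_\nu-H_\nu+h$, so that $h\in[H_\nu,2H_\nu]$. Apply Taylor's theorem at $M_\nu-H_\nu$. Since $H_\nu=M_\nu^{o(1)}$, formula (10) becomes
$$\frac{u_n}{W(n)}=\sum_\theta\sum_{s\le s_1}c_{\theta,s,\nu}\,e(\theta h)h^s+O(M_\nu^{-C-1}),\qquad\max_{\theta,s}|c_{\theta,s,\nu}|\gg M_\nu^{-C}.$$

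Divide by the largest coefficient. The error becomes $O(1/M_\nu)$, which is zero in $\mathbb K$ at the scale $(H_\nu)$. The normalized coefficients define elements $c_{\theta,s}\in\mathbb K$, not all zero. Thus
$$\sum_{\theta,s} c_{\theta,s}\,e(\theta h)h^s=0$$
at every point of a large family of integers $h\in[H_\nu,2H_\nu]$. This contradicts Proposition 4.2, applied with $Q_0=0$, all $\psi=0$, and amplitudes $x^s$.

Both cases are impossible, so Theorem B is proved. ∎

*Proof of Corollary C.* Finite unions of thin sets are thin, so part 1 follows at once from Theorem B.

For part 2, the coordinates of the orbit are holonomic sequences, and so is every polynomial in them. Apply Theorem B to finitely many defining equations of the subvariety, using a common modulus. On each residue class, either all the equations eventually vanish along the orbit, or their common zeros form a thin set. ∎

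## References

- [Am] Y. Amice, *Interpolation p-adique*, Bull. Soc. Math. France 92 (1964).
- [An] J. An, *Wilf conjecture*, arXiv preprint, July 2008.
- [And] Y. André, *Sur la conjecture des p-courbures de Grothendieck–Katz et un problème de Dwork*, in Geometric Aspects of Dwork Theory, de Gruyter, 2004.
- [Ba] A. Baker, *Transcendental Number Theory*, Cambridge University Press, 1975.
- [BBY] J. Bell, S. Burris, K. Yeats, *On the set of zero coefficients of a function satisfying a linear differential equation*, Math. Proc. Cambridge Philos. Soc. 153 (2012).
- [Be] J.-P. Bézivin, *Une généralisation du théorème de Skolem–Mahler–Lech*, Quart. J. Math. 40 (1989).
- [BGKT] R. Benedetto, D. Ghioca, P. Kurlberg, T. Tucker, *A gap principle for dynamics*, Compositio Math. 146 (2010).
- [BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.
- [BGT] J. Bell, D. Ghioca, T. Tucker, *The dynamical Mordell–Lang problem for Noetherian spaces*, Funct. Approx. Comment. Math. 53 (2015).
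- [BK] G. Binyamini, F. Kato, *Rational points of rigid-analytic sets: a Pila–Wilkie type theorem*, arXiv:2203.10530.
- [BL] J.-P. Bézivin, V. Laohakosol, *On the theorem of Skolem–Mahler–Lech*, Exposition. Math. 9 (1991).
- [BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).
- [Ca] J. M. Campbell, *The finitude of the fibers of the complementary Bell numbers*, arXiv:2608.00575.
- [CC] D. V. Chudnovsky, G. V. Chudnovsky, *Applications of Padé approximations to the Grothendieck conjecture on linear differential equations*, in Lecture Notes in Math. 1135, 1985.
- [KM] B. Kadets, D. Mangoubi, *Root sharing and 2-adic interpolation for Legendre polynomials*, arXiv:2611.09312.
- [LR] A. H. Lightstone, A. Robinson, *Nonarchimedean Fields and Asymptotic Expansions*, North-Holland, 1975.
- [Me] C. Methfessel, *On the zeros of recurrence sequences with non-constant coefficients*, Arch. Math. 74 (2000).
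- [MW] D. Mangoubi, A. Weller Kadets, *On common roots of Legendre polynomials*, preprint.
- [PS] M. van der Put, M. Singer, *Galois Theory of Difference Equations*, Lecture Notes in Math. 1666, 1997.
- [PW] J. Pila, A. Wilkie, *The rational points of a definable set*, Duke Math. J. 133 (2006).
- [Ru] L. Rubel, *Some research problems about algebraic differential equations*, Trans. Amer. Math. Soc. 280 (1983).
- [Tu] H. Turrittin, *The formal theory of systems of irregular homogeneous linear difference and differential equations*, Bol. Soc. Mat. Mexicana 5 (1960).
- [Wi] M. Wibmer, *Skolem–Mahler–Lech type theorems and Picard–Vessiot theory*, J. Eur. Math. Soc. 17 (2015).
- [Ya] S. Yang, *Very sparse return sets in arithmetic dynamics*, arXiv:2609.32181.
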